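\documentclass[12pt]{amsart}
\usepackage{amssymb}

\swapnumbers
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cC}{\mathcal C}
\newcommand{\cK}{\mathcal K}
\newcommand{\cP}{\mathcal P}
\newcommand{\e}{\varepsilon}
\newcommand{\vr}{\varphi}
\newcommand{\ga}{\gamma}
\newcommand{\de}{\delta}
\newcommand{\la}{\lambda}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\title[A Bernstein theorem]{A Bernstein theorem for periodic metrics on $\R^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\thanks{{\bf Keywords:} Bernstein problem, plane-like minimizers, stable norm,
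calibrations, Aubry-Mather theory.}
\thanks{{\bf AMS 2020 Math. Subject Classification:} 49Q05, 53A10, 35B27, 37J51.}

\begin{abstract}
For any periodic Riemannian metric on $\R^3$, an area minimizing boundary of
finite genus stays within a uniform distance of a plane. If the metric is $C^0$
close to a flat one, this holds for all area minimizing boundaries.
\end{abstract}

\maketitle

\section{Introduction and statement of results}

Let $g$ be a smooth Riemannian metric on $\R^3$, invariant under $\Z^3$.
Distances, normals and the measure $\cH^2$ are Euclidean. The $g$-area of a
surface with unit normal $n$ is $\int a(x,n)\,d\cH^2$, where
$a(x,n)=\sqrt{\det g(x)}\,|n|_{g(x)^{-1}}$. For a vector valued measure $T$ put
$|T|_g=a(x,dT/d|T|)\,|T|$.

Let $E$ be a set of locally finite perimeter such that neither $E$ nor its
complement is null. We call $E$ a {\it minimizer} if
$|D\chi_E|_g(B)\le|D\chi_{E'}|_g(B)$ whenever $E\triangle E'$ is relatively
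compact in a ball $B$. We can take $E$ open, and then $\Sigma=\partial E$ is a
smooth properly embedded surface. A minimizer is {\it $M$-plane-like} if, for
some unit vector $\nu$ and some $t\in\R$,
$$\{\nu\cdot x<t-M\}\subset E\subset\{\nu\cdot x<t+M\}.$$

For periodic metrics on $\R^2$, Hedlund~\cite{H} showed that every line is at
bounded distance from a minimizing geodesic and, conversely, that every
minimizing geodesic is at bounded distance from a line. The first statement was
extended to hypersurfaces, in various settings, by Moser~\cite{Mo},
Bangert~\cite{B2} and Caffarelli and de la Llave~\cite{CL}. The converse is the
periodic Bernstein problem: {\it is every minimizer plane-like?} It belongs with
the questions of Moser and Bangert about which minimizers their theory
describes, see \cite{B1,JV}. For a flat metric on $\R^3$ the answer is
yes~\cite{Fl}. It is no in $\R^8$, because of Simons' cone, and for general
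elliptic integrands it is no already in $\R^4$~\cite{Mg}. The closest periodic
result we know is the Liouville theorem of Moser and Struwe~\cite{MS}, for
graphs of linear growth and integrands that do not depend on the height.

\begin{theorem}\label{main}
There is $M=M(g)$ such that a minimizer $E$ is $M$-plane-like in each of the
following cases.
\begin{enumerate}
\item $\Sigma$ has finite genus.
\item $\Sigma$, with the distance of $\R^3$, is quasi-isometric to $\R^2$.
\item $(1+\de_0)^{-1}g_0\le g\le(1+\de_0)g_0$ for some constant metric $g_0$.
Here $\de_0>0$ is an absolute constant.
\end{enumerate}
\end{theorem}

Item 1 covers all minimizers bounded by a topological plane, and so all
minimizing entire graphs, whatever their growth. The condition in item~2 is also
necessary, so it characterizes the plane-like minimizers. Item~3 assumes nothing
about $E$ or about the derivatives of $g$. We do not settle the remaining case,
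that of an arbitrary minimizer of infinite genus in a metric far from the flat
ones.

We use the following standard facts of geometric measure theory~\cite{Fe}.

\begin{proposition}\label{basic}
There are $c,C>0$, depending only on $g$, such that for every minimizer $E$,
$x\in\Sigma$ and $r>0$:
\begin{enumerate}
\item In $B_c(x)$, the set $E$ is the subgraph of a function with $C^3$ norm at
most $C$.
\item $\cH^2(\Sigma\cap B_r(x))\le Cr^2$, and the component of
$\Sigma\cap B_r(x)$ through $x$ has area at least $cr^2$.
\item For any $y$, a component of $B_r(y)\setminus\Sigma$ that meets
$B_{r/2}(y)$ has volume at least $cr^3$. Both $B_r(x)\cap E$ and
$B_r(x)\setminus E$ contain balls of radius $cr$.
\item $|D\chi_E|_g(B)\le|D(\chi_E+v)|_g(B)$ for all $v\in BV$ with compact
support in $B$. A compact piece of $\Sigma$ whose boundary has length $\ell$
has area at most $C\ell^2$.
\end{enumerate}
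\end{proposition}

A {\it calibration} is a bounded periodic divergence free field $\zeta$ such
that $\zeta(x)\cdot n\le a(x,n)$ for all $n$. Calibrations are the counterpart,
in codimension one, of the subsolutions of a Hamilton-Jacobi equation. Let $W$
be the set of their mean values. The {\it stable norm} is
$$\vr(n)=\max_{z\in W}z\cdot n.$$
Replacing $a$ by $\vr$ we define $|T|_\vr$ and {\it $\vr$-minimizers}. For a
$\vr$-minimizer $G$, write $T_G=-D\chi_G=n_G\,\cH^2|_{\partial G}$, where
$\partial G$ is the support of $T_G$. The area of $\partial G\cap B_r(x)$ is
comparable to $r^2$ for $x\in\partial G$, and the inequality in item~4 above
holds for $G$.

Item 1 of the next proposition is due to Auer and Bangert~\cite{AB}, see
also~\cite{CGN}. Item 2 is the homogenization theorem for
perimeters~\cite{AmB,CT}, combined with the density estimates.

\begin{proposition}\label{homog}\quad
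\begin{enumerate}
\item $\vr$ is a norm with strictly convex unit ball.
\item Let $x_j\in\Sigma$, $r_j\to\infty$, $E_j=(E-x_j)/r_j$ and
$g_j(x)=g(x_j+r_jx)$. A subsequence of $E_j$ converges in $L^1_{loc}$ to a
$\vr$-minimizer $G$. Along it, $\partial E_j\to\partial G$ locally in the
Hausdorff sense and $|D\chi_{E_j}|_{g_j}\rightharpoonup|T_G|_\vr$.
\end{enumerate}
\end{proposition}

We call such a set $G$ a {\it blow-down} of $E$. In general $\vr$ is neither
differentiable nor uniformly elliptic, and the usual monotonicity formula is not
available~\cite{Al}. Goering~\cite{Go} proved the Bernstein theorem for such
norms in $\R^2$. In $\R^3$ we prove it for parametrized planes.

\begin{definition}
For $F\in W^{1,2}_{loc}(\C,\R^3)$ let $N=N_F=\partial_1F\times\partial_2F$. A
continuous nonconstant $F$ is a {\it sheet} of a $\vr$-minimizer $G$ if
\begin{enumerate}
\item $|dF|^2\le K|N|$ almost everywhere, for some constant $K$;
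\item $F_\#(|N|\,d\xi)\le\cH^2|_{\partial G}$, and $N/|N|=n_G\circ F$ almost
everywhere on $\{N\ne0\}$.
\end{enumerate}
A sheet $F_\infty$, of any $\vr$-minimizer, is {\it tangent to $F$ at infinity}
if there are $b_j,r_j\to\infty$ such that $F_j=(F(b_j\,\cdot)-F(0))/r_j$
converges locally uniformly to $F_\infty$ and
$\vr(N_{F_j})\,d\xi\rightharpoonup\vr(N_{F_\infty})\,d\xi$.
\end{definition}

By an {\it oriented plane} we mean a measure $n\,\cH^2|_\Pi$, where $\Pi$ is a
plane and $n$ is a constant unit normal.

\begin{theorem}\label{sheets}
Let $\vr$ be any norm on $\R^3$ with strictly convex unit ball. If a sheet $F$
has a tangent sheet at infinity, then $F_\#(N\,d\xi)$ is an oriented plane
through $F(0)$.
\end{theorem}

In section~\ref{s.blow} we deduce that in the three cases of
theorem~\ref{main} all blow-downs are half-spaces. This still allows the normal
to drift from one scale to the next. We rule that out in section~\ref{s.plane}:

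\begin{theorem}\label{flat}
There is $M=M(g)$ such that a minimizer whose blow-downs are all half-spaces is
$M$-plane-like.
\end{theorem}

\section{The conjugate surface}\label{s.conj}

In this section $\vr$ is any norm with strictly convex unit ball, and $W$ is the
dual unit ball. We use a parametric version of the conjugate function of a
planar elliptic equation. For degenerate equations, conjugate functions were
exploited by Lacombe and Lamy~\cite{LL}, following the work of De Silva and
Savin~\cite{DS}; see also~\cite{LT}.

The boundary of $W$ is $C^1$. For $z\in\partial W$ let $\nu(z)$ be the outer
normal, scaled so that $\vr(\nu(z))=\nu(z)\cdot z=1$. The map $\nu$ is
continuous and odd. For $z\in W$ and $n\ne0$,
\begin{equation}\label{dual}
z\cdot n=\vr(n)\iff z\in\partial W\text{ and }n=\vr(n)\,\nu(z).
\end{equation}

A {\it part} of $T_G$ is a measure $T=\theta\,T_G$ with $0\le\theta\le1$. By the
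triangle inequality, parts are minimizing: $|T|_\vr(B)\le|T+S|_\vr(B)$ for every
curl free measure $S$ with compact support in $B$. In particular a sheet
minimizes $\int\vr(N)$ under compactly supported perturbations.

\begin{remark}\label{wedge}
Two oriented planes that meet along a line cannot both be parts of $T_G$.
Otherwise the boundary of a wedge would be a part. Cut a triangular prism off
the edge of this wedge. By strict convexity the gain is proportional to the
length of the prism, while the cost of its two ends is fixed.
\end{remark}

\begin{lemma}\label{multiplier}
Suppose that a $W^{1,2}_{loc}$ map $F$, from a plane or a cylinder to $\R^3$,
minimizes $\int\vr(N)$ under smooth compactly supported perturbations. Then
there is a measurable $Z$ with values in $W$ such that $Z\cdot N=\vr(N)$ and the
form $Z\times dF$ is closed.
\end{lemma}

\begin{proof}
For $Y\in L^1$ let $p(Y)=\int\vr'(N;Y)$, where $\vr'$ is the directional
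derivative. The functional $p$ is sublinear. It is nonnegative on the space of
the fields $\partial_1\psi\times\partial_2F+\partial_1F\times\partial_2\psi$,
$\psi\in C_c^\infty$. By the Hahn-Banach theorem some $Z\in L^\infty$
annihilates this space and satisfies $\int Z\cdot Y\le p(Y)$ for all $Y$. The
first property says that $Z\times dF$ is closed, and the second that
$Z\in\partial\vr(N)$.
\end{proof}

\begin{lemma}\label{cone}
Let $T=\theta\,T_G\ne0$ be curl free, with $\theta\in\{0,1\}$ and $x\cdot T=0$.
Then $T$ is an oriented plane.
\end{lemma}

\begin{proof}
We have $T=Dv$ with $v$ homogeneous of degree zero. So $T$ is the cone over an
integral $1$-cycle of the unit sphere. This cycle is a sum, without
cancellation, of simple closed Lipschitz curves~\cite[4.2.25]{Fe}. By
remark~\ref{wedge} it suffices to show that each such curve $\ga$ is a great
circle.

Parametrize $\ga$ by arc length, let $n=\ga\times\ga'$, and apply
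lemma~\ref{multiplier} to $(r,s)\mapsto r\ga(s)$. The admissible fields $Z$ form
a weak* compact convex set which is invariant under dilations of $r$. By the
Markov-Kakutani theorem one of them does not depend on $r$. It satisfies
\begin{equation}\label{ode}
Z\cdot n=\vr(n),\qquad (Z\times\ga)'=Z\times\ga'.
\end{equation}
Let $(Z_1,n_1)$ and $(Z_2,n_2)$ be essential limits of $(Z,n)$ at a point $s$.
Since $Z\times\ga$ is continuous, $Z_1-Z_2$ is parallel to $\ga(s)$. Hence
$Z_2\cdot n_1=Z_1\cdot n_1=\vr(n_1)$, and $n_1=n_2$ by~\eqref{dual}. Thus $n$ is
continuous and $\ga$ is $C^1$.

The equations~\eqref{ode} persist if we reparametrize $\ga$ or multiply it by a
positive $C^1$ function. So locally, after a rotation, we can take
$\ga(s)=(1,s,u(s))$, with $n=(su'-u,-u',1)$. Let $\Lambda=e_1\cdot Z$. The
vector product of $e_1$ with the second equation gives
$(Z-\Lambda\ga)'=-\Lambda\ga'$. Also $n(t)\cdot\ga(t)=0$ and
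$n(t)\cdot\ga'(\tau)=u'(\tau)-u'(t)$. Therefore, for almost every $s$ and, by
continuity, for every $t$,
\begin{equation}\label{excess}
\vr(n(t))-Z(s)\cdot n(t)=
\int_s^t\bigl(\Lambda(s)-\Lambda(\tau)\bigr)\bigl(u'(\tau)-u'(t)\bigr)\,d\tau.
\end{equation}

If $u'$ is not constant, choose $t_1<t_2$ such that $u'(t_1)\ne u'(t_2)$ are the
extreme values of $u'$ on $[t_1,t_2]$. If $u'(t_1)<u'(t_2)$, take
$s\in(t_1,t_2)$ with $\Lambda(s)$ within $\de$ of the essential supremum of
$\Lambda$ on this interval. In the other case use the essential infimum. Then
\eqref{excess} is at most $C\de$ both for $t=t_1$ and for $t=t_2$. Letting
$\de\to0$ we get $z\in W$ with $z\cdot n(t_i)=\vr(n(t_i))$ for $i=1,2$. This
contradicts~\eqref{dual}. So $\ga$ is locally, and hence globally, a great
circle.
\end{proof}

Now let $F$ be a sheet with $F(0)=0$. By the definition,
\begin{equation}\label{growth}
\int_{\{|F|<r\}}|dF|^2\le Cr^2 .
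\end{equation}
Let $u,v\in W^{1,2}_{loc}$ satisfy $|du|,|dv|\le C|dF|$, with $u$ bounded and
zero where $|F|\ge r$. Then
\begin{equation}\label{parts}
\int_\C du\wedge dv=0.
\end{equation}
To see this, multiply $u$ by logarithmic cutoffs, whose Dirichlet integrals tend
to zero, and use~\eqref{growth}. It follows that $F_\#(N\,d\xi)$ is curl free.
By the area formula it is a part of $T_G$ with $\theta\in\{0,1\}$.

A {\it conjugate} of $F$ is a map $F^*$ with $F^*(0)=0$ and $dF^*=Z\times dF$,
where $Z$ is as in lemma~\ref{multiplier}. The isoperimetric inequality gives
$\int_{D(\xi,\theta b)}|dF|^2\le\theta^\alpha\int_{D(\xi,b)}|dF|^2$ for all
discs and all $\theta<1$, with $\alpha=\alpha(K,\vr)>0$. By Morrey's lemma,
$F^*$ is locally H\"older continuous, with bounds in terms of the energy of $F$.

For $v,w\in\R^3$, since $w\cdot dF^*=(w\times Z)\cdot dF$,
\begin{equation}\label{minors}
d(w\cdot F^*)\wedge d(v\cdot F)=
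\bigl[\vr(N)\,(v\cdot w)-(N\cdot w)(Z\cdot v)\bigr]\,d\xi .
\end{equation}
For $z\in\partial W$ define
$$\Phi_z=\bigl(z\cdot F^*,\ \nu(z)\cdot F\bigr):\C\to\R^2 .$$
As $|Z\cdot\nu(z)|\le1$, the Jacobian $J_z$ of $\Phi_z$ satisfies
\begin{equation}\label{jac}
J_z\ge\vr(N)-|z\cdot N|\ge0 .
\end{equation}
By~\eqref{dual}, $J_z>0$ unless $N$ is parallel to $\nu(z)$.

Let $Q_\e=(-\e,\e)^2$. If $U$ is a disc and $y\notin\Phi_z(\partial U)$, then
for small $\e$
\begin{equation}\label{degree}
\int_{U\cap\Phi_z^{-1}(y+Q_\e)}J_z=4\e^2\deg(\Phi_z,U,y).
\end{equation}
Call $\xi$ {\it regular} if $N(\xi)\ne0$, the map $(F,F^*)$ is differentiable at
$\xi$ in the $W^{1,2}$ sense, and \eqref{jac} holds at $\xi$ for all $z$. Almost
every point of $\{N\ne0\}$ is regular. At a regular point the rescaled maps
converge to the differential uniformly on suitable circles. So if $N(\xi)$ is
not parallel to $\nu(z)$, there are arbitrarily small discs $U$ around $\xi$
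with $\deg(\Phi_z,U,\Phi_z(\xi))=1$.

The following Crofton type bound on the zeros of $\Phi_z$ takes the place of a
monotonicity formula. Let $\omega$ be the radial projection to $\partial W$ of
the area of the unit sphere.

\begin{lemma}\label{crofton}
There is $C$ such that for all $\e>0$
$$\int_{\partial W}\Bigl(\e^{-2}\int_{\Phi_z^{-1}(Q_\e)}J_z\Bigr)\,d\omega(z)\le C.$$
\end{lemma}

\begin{proof}
For $y\in\R^3$ write $|y|_\e=\max\{|y|,\e\}$ and $A_y=\{z:|z\cdot y|<\e\}$. Then
$$\omega(A_y)\le\frac{C\e}{|y|_\e},\qquad
\int_{A_y}\bigl(\vr(n)-|z\cdot n|\bigr)\,d\omega\ge\frac{c\,\e\,|n|}{|y|_\e}.$$
The second inequality holds because $|z\cdot n|\le\vr(n)/2$ on a cap of fixed
size around a direction orthogonal to both $y$ and $n$.

Let $\beta(t)$ be $t/\e$ truncated to $[-1,1]$. Let $\eta=\eta_0(F/r)$, where
the smooth cutoff $\eta_0$ equals $1$ on $B_1$ and is supported in $B_2$. Apply
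\eqref{parts} to $u=\eta\,\beta(z\cdot F^*)$ and $v=\nu(z)\cdot F$.
By~\eqref{growth},
$$\e^{-1}\int_{\{|z\cdot F^*|<\e\}}\eta\,J_z\le C\int|d\eta|\,|dF|\le Cr .$$
Integrating in $z$ and using~\eqref{jac} we get, for every $r$,
\begin{equation}\label{hardy}
\int_{\{|F|<r\}}\frac{|dF|^2}{|F^*|_\e}\le Cr .
\end{equation}
Next apply~\eqref{parts} to $u=\eta\,\beta(\nu(z)\cdot F)$ and
$v=\beta(z\cdot F^*)$. This gives
$$\e^{-2}\int_{\Phi_z^{-1}(Q_\e)}\eta\,J_z\le
\frac C{r\e}\int_{\{|F|<2r,\ |z\cdot F^*|<\e\}}|dF|^2 .$$
By~\eqref{hardy}, the integral in $z$ of the right hand side is bounded
independently of $r$ and $\e$. Let $r\to\infty$.
\end{proof}

\noindent{\bf Proof of theorem~\ref{sheets}:}

Assume $F(0)=0$, fix a conjugate $F^*$, and let $F_j^*=F^*(b_j\,\cdot)/r_j$,
with corresponding fields $Z_j$. A subsequence converges, locally uniformly and
weakly in $W^{1,2}_{loc}$, to a map $F^*_\infty$. Write $N_j$, $N_\infty$ for
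$N_{F_j}$, $N_{F_\infty}$.

We first check that $F^*_\infty$ is a conjugate of $F_\infty$. The $2\times2$
minors of $d(F_j,F_j^*)$ converge as measures to those of the limit.
By~\eqref{minors}, $N_j\otimes Z_j\,d\xi$ converges to $A\,d\xi$ for some
$A\in L^1_{loc}$. The triple $(N_\infty,\vr(N_\infty),A)$ takes values in the
convex cone generated by the compact set
$\{(\nu(z),1,\nu(z)\otimes z):z\in\partial W\}$. By strict convexity
$A=N_\infty\otimes Z$, with $Z\in W$ and $Z\cdot N_\infty=\vr(N_\infty)$. So
\eqref{minors} holds in the limit, and it determines
$dF^*_\infty=Z\times dF_\infty$ where $N_\infty\ne0$. Elsewhere both sides
vanish, because $|dF^*_\infty|^2\le C\vr(N_\infty)$ by lower semicontinuity. Let
$\Phi^\infty_z$ be the maps associated with $(F_\infty,F^*_\infty)$.

Suppose that $F_\infty\cdot N_\infty\ne0$ at a regular point $\xi$. Then
$\xi\ne0$. The map $z\mapsto\Phi^\infty_z(\xi)$ is odd, so by the Borsuk-Ulam
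theorem it vanishes at some $z_0$. Since $\nu(z_0)\cdot F_\infty(\xi)=0$, the
vector $N_\infty(\xi)$ is not parallel to $\nu(z_0)$. Hence
$\deg(\Phi^\infty_{z_0},U,0)=1$ for a disc $U$ with $0\notin\overline U$. It
follows that $\deg(\Phi_z,b_jU,0)=1$ for all large $j$ and all $z$ in a fixed
neighbourhood of $z_0$. Infinitely many of the discs $b_jU$ are pairwise
disjoint. By~\eqref{degree} and Fatou's lemma, this contradicts
lemma~\ref{crofton}.

Thus $F_\infty\cdot N_\infty=0$ almost everywhere. By lemma~\ref{cone},
$F_{\infty\#}(N_\infty\,d\xi)$ is an oriented plane $n_0\,\cH^2|_{\Pi_0}$. Then
$n_0\cdot dF_\infty=0$, and $F_\infty:\C\to\Pi_0$ is a quasiregular map which
takes almost every value once. By Sto\"\i low's factorization it is a
quasiconformal homeomorphism. The map $F_\infty^*\circ F_\infty^{-1}$ has
bounded differential, so it is Lipschitz.

Let $\nu(z)$ not be parallel to $n_0$. The second component of
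$\Phi_z^\infty\circ F_\infty^{-1}$ is linear, and by~\eqref{jac} the Jacobian of
this map is bounded below by a positive constant. So the first component is
strictly monotone along the level lines of the second, and $\Phi^\infty_z$ is
injective. Therefore, for every $y\in\R^2$,
\begin{equation}\label{one}
\deg(\Phi_z,D(0,b_j),y)=1\qquad\text{for large }j.
\end{equation}

Take regular points $\xi\ne\xi'$ of $F$. By the Borsuk-Ulam theorem,
$\Phi_z(\xi)=\Phi_z(\xi')$ for some $z$. If $\nu(z)$ were parallel to none of
$n_0$, $N(\xi)$, $N(\xi')$, then each of the two points would contribute $1$ to
the degree in~\eqref{one}. This is impossible by~\eqref{jac}
and~\eqref{degree}. So
\begin{equation}\label{pairs}
F(\xi')-F(\xi)\ \text{ is orthogonal to one of }\ n_0,\ N(\xi),\ N(\xi').
\end{equation}
Let $\mu=F_\#(|N|\,d\xi)$. By~\eqref{pairs} and Fubini's theorem, no nonzero
restriction of $\mu$ gives zero mass to every plane. Hence $\mu$ is carried by
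countably many planes. On the preimage of such a plane, $N$ is almost everywhere
normal to it.

Suppose that two distinct planes $\Pi$, $\Pi'$ have positive mass. Lines are
$\mu$-null, so for almost every pair in $\Pi\times\Pi'$ only the first
alternative in~\eqref{pairs} can hold. Then $\Pi$ and $\Pi'$ are the same level
set of $n_0\cdot x$, a contradiction. So $\mu$ is carried by one plane $\Pi$.
The normal component of $dF$ vanishes, so $F(\C)\subset\Pi$. Finally
$F_\#(N\,d\xi)$ is curl free and has multiplicity one, so it is an oriented
plane. \qed

\section{Blow-downs}\label{s.blow}

Suppose that $\Sigma$ has finite genus. By item~2 of proposition~\ref{basic} it
has finitely many ends, so outside a compact set it is a finite union of annuli.
These are parabolic, because the area grows quadratically. For each end we
choose a smooth map $X:\C\to\R^3$ whose restriction to $\{|\xi|\ge1\}$ is a
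$g$-conformal parametrization of the end, with $N_X$ pointing out of $E$. Put
$$d(\xi,b)=1+\diam X(D(\xi,b)),\qquad e(\xi,b)=\int_{D(\xi,b)}|dX|^2 .$$

\begin{lemma}\label{doubling}
There are $C,\alpha>0$ such that for all $\xi$, $b$ and $0<\theta<1$:
\begin{enumerate}
\item $e(\xi,b)\le C\,d(\xi,b)^2$ and $d(\xi,b)^2\le C\,(1+e(\xi,2b))$.
\item $e(\xi,\theta b)\le\theta^\alpha e(\xi,b)+C$.
\item $d(\xi,2b)\le C\,d(\xi,b)$.
\end{enumerate}
\end{lemma}

\begin{proof}
A compact piece of $\Sigma$ whose boundary lies in two balls of radius $s$ stays
within distance $Cs$ of them. Indeed, we can cut it along concentric spheres of
radii in $[s,2s]$ so that the outer part has boundary of length at most $Cs$.
That part has area at most $Cs^2$, and we apply the lower area bound. Taking one
of the balls to contain $X(D(0,1))$, we get
\begin{equation}\label{hull}
d(\xi,b)\le C_1\bigl(1+\diam X(\partial D(\xi,t))\bigr)\qquad\text{for }t\ge b.
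\end{equation}
Item 1 follows from the upper area bound, from~\eqref{hull} and from the
Courant-Lebesgue lemma. The isoperimetric inequality gives
$e\le Cb\,\partial_be+C$, which implies item~2.

For item~3 put $\ell=\log\bigl(d(\xi,2b)/(4C_1d(\xi,b))\bigr)$ and suppose that
$\ell\ge1$. Let $f$ be $\log\bigl(|X-X(\xi)|/d(\xi,b)\bigr)$ truncated to
$[0,\ell]$. The area bound on dyadic shells gives $\int|df|^2\le C\ell$. The
function $f$ vanishes on $D(\xi,b)$. By~\eqref{hull} it takes the value $\ell$
on each circle $\partial D(\xi,t)$, $2b\le t\le3b$. Poincar\'e's inequality, on
$D(\xi,3b)$ and on these circles, gives $\ell^2\le C\int|df|^2$. So $\ell\le C$.
\end{proof}

\begin{lemma}\label{limit}
Let $\xi_j\in\C$, $x_j=X(\xi_j)$ and $r_j\to\infty$, and suppose that
$d(\xi_j,b_j)/r_j\to1$. Along a subsequence, $E_j=(E-x_j)/r_j$ converges to a
$\vr$-minimizer $G$, and $F_j=(X(\xi_j+b_j\,\cdot)-x_j)/r_j$ converges locally
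uniformly to a sheet $F$ of $G$. The $g_j$-area measures $m_j$ of the maps $F_j$
converge to $\vr(N_F)\,d\xi$. Moreover $F$ has a tangent sheet at infinity.
\end{lemma}

\begin{proof}
The points $x_j$ are at bounded distance from $\Sigma$, so
proposition~\ref{homog} applies. By lemma~\ref{doubling} we may assume that
$F_j$ converges, locally uniformly and weakly in $W^{1,2}_{loc}$, to a
continuous nonconstant map $F$, and that $m_j\rightharpoonup m$. By
conformality, $|dF|^2\,d\xi\le Cm$.

Take $\psi\in C_c^\infty(\C)$ with $0\le\psi\le1$, and put
$$S_j=-D\chi_{E_j}-F_{j\#}(\psi N_{F_j}\,d\xi),\qquad
S=T_G-F_\#(\psi N\,d\xi).$$
Then $S_j\rightharpoonup S$, and the measures $\curl S_j$ are bounded. Since $X$
is an embedding outside the unit disc,
$|S_j|_{g_j}\rightharpoonup|T_G|_\vr-F_\#(\psi m)$.

Let $z\in W$ and $\de>0$. Mollifying a calibration we obtain a smooth periodic
field $Y$ with $(z+\curl Y)\cdot n\le(1+\de)\,a(x,n)$. After rescaling,
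$\curl Y$ is the curl of a field of size $O(1/r_j)$. So, when we test $S_j$
against $z+\curl Y$ times a cutoff, the contribution of $\curl Y$ tends to zero.
Hence
$$|S|_\vr\le|T_G|_\vr-F_\#(\psi m).$$
Testing $F_{j\#}(\psi N_{F_j}\,d\xi)$ in the same way gives
$\vr(N)\,d\xi\le m$.

Choose a Borel map $\zeta$ with values in $W$ and $\zeta\cdot n_G=\vr(n_G)$.
Then $\zeta\cdot S\le|S|_\vr$ implies
$$\int\psi\,dm\le\int\psi\,\zeta(F)\cdot N\le\int\psi\,\vr(N)\le\int\psi\,dm .$$
Thus $m=\vr(N)\,d\xi$ and, by~\eqref{dual}, $N/|N|=n_G\circ F$ where $N\ne0$.
Since also $F_\#m\le|T_G|_\vr$, the map $F$ is a sheet.

By lemma~\ref{doubling}, $\rho_b=\diam F(D(0,b))$ tends to infinity with $b$.
The maps $F_j(b\,\cdot)/\rho_b$ are again rescalings of $X$. Let $b\to\infty$,
with $j=j(b)$ growing fast enough, and apply to them what we have just proved.
The limit is a sheet tangent to $F$ at infinity.
\end{proof}

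\noindent{\bf Proof of theorem~\ref{main}:}

By theorem~\ref{flat} it is enough to show that every blow-down $G$ is a
half-space.

Suppose that $\Sigma$ has finite genus, and let $y\in\partial G$. Apply
lemma~\ref{limit}, at the scales that define $G$, to points of an end whose
rescalings converge to $y$. By theorem~\ref{sheets}, some oriented plane through
$y$ is a part of $T_G$. So $\partial G$ is a union of planes. They are finite in
number by the area bound, and parallel by remark~\ref{wedge}. If there were two,
a slab would be a component of $G$ or of its complement, and removing a wide
piece of it would lower the perimeter. So $G$ is a half-space.

In the other two cases, the boundary of every blow-down is the image of a
quasisymmetric embedding $F:\C\to\R^3$. In case~2 we obtain a bi-Lipschitz $F$
as a limit of rescaled quasi-isometries. In case~3, use linear coordinates in
which $g_0$ is Euclidean. By compactness and the classical Bernstein
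theorem~\cite{Fl}, for small $\de_0$ the boundary of any $\vr$-minimizer is
Reifenberg flat, with a small constant, at all points and scales.
By~\cite{R} it is a linearly locally connected topological plane. It is also
complete, unbounded and Ahlfors $2$-regular. Such a space is quasisymmetric to
$\C$, by Wildrick's version~\cite{Wi} of the theorem of Bonk and Kleiner.

A quasisymmetric embedding of $\C$ whose image has locally finite area is in
$W^{1,2}_{loc}$ and satisfies $|dF|^2\le K|N|$, see~\cite{V}. The measure
$F_\#(N\,d\xi)$ is nonzero, curl free, of multiplicity one and supported on
$\partial G$. The complement of $\partial G$ has two components, so this measure
is $\pm T_G$. After a reflection, $F$ is a sheet.

Normalized quasisymmetric embeddings with a fixed distortion form a compact
family. So suitable rescalings of $F$ converge to a quasisymmetric
parametrization of the boundary of another blow-down. The perimeter measures
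converge, and hence so do their pull-backs to $\C$. Thus $F$ has a tangent sheet
at infinity. By theorem~\ref{sheets}, $\partial G$ is a plane. \qed

\section{Plane-like minimizers}\label{s.plane}

Here $E$ is a minimizer whose blow-downs are all half-spaces, and constants may
depend on $E$. We compare $E$ with the monotone rearrangement of its lattice
translates, as is usual in Aubry-Mather theory, and we run an iteration of
De~Giorgi type.

Put the origin on $\Sigma$. There is a unit vector $\nu$ such that for every
$\e>0$ and for arbitrarily large $R$,
\begin{equation}\label{slab}
\{\nu\cdot x<-\e R\}\cap B_{4R}\subset E\cap B_{4R}\subset\{\nu\cdot x<\e R\}.
\end{equation}
Let $\cC(\la)=\{v:\nu\cdot v\ge\la|v|\}$. A {\it chord} is a segment $[x,y]$
with endpoints in $\Sigma\cap B_{4R}$, named so that its {\it vector} $y-x$ lies
in $\cC(0)$. For $k\in\Z^3$, a point $p\in\Z^3$ is a {\it $k$-reversal} if
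$$B_2(p)\cap E=\emptyset\qquad\text{and}\qquad B_2(p+k)\subset E.$$
Finally let $\cK(\la,L)=\{k\in\Z^3\cap\cC(\la):L\le|k|\le4L\}$.

We need two lemmas, which are proved below. The first says that long chords
produce many reversals. The second says that reversals force the chords to fill
a large volume.

\begin{lemma}\label{chords}
There are $A,c>0$ with the following property. Let $0<\la,\Delta\le1$ and
$L=A/\Delta$. Let $[x,y]$ be a chord of length $d\ge(1+\Delta)L$ with vector in
$\cC(\la+\Delta)$. Then there are at least $c\Delta^2d^2$ pairs $(p,k)$ such
that $k\in\cK(\la,L)$ and $p\in B_{2d}(x)$ is a $k$-reversal.
\end{lemma}

\begin{lemma}\label{sorting}
There is $C$ with the following property. Assume~\eqref{slab} with
$\e\le\la/20$. Let $0\ne k\in\Z^3\cap\cC(\la)$, let $\cP$ be a set of
$k$-reversals in $B_{2R}$, and let $C|k|\le\sigma\le\la R/20$. Let $I$ be the
union of the chords that are parallel to $k$, have length at least $|k|$, and
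lie within distance $2\sigma$ of $\cP+\R k$. Then
$$\#\cP\le e^{C|k|^2}\,\frac{\vol I}{\sigma}.$$
\end{lemma}

\noindent{\bf Proof of theorem~\ref{flat}:}

Fix $0<\la<1/3$. For $i\ge0$ put
\begin{gather*}
\la_i=\Bigl(2-\frac1{i+1}\Bigr)\la,\qquad
\Delta_i=\frac{\la_{i+1}-\la_i}2,\qquad L_i=\frac A{\Delta_i},\\
\rho_i=(1+2^{-i})R,\qquad \de_i=2^{-i}R/20,
\end{gather*}
and let $\Delta_{-1}=\la/2$. Note that $L_{i+1}\ge(1+\Delta_i)L_i$ and
$\rho_i-\rho_{i+1}=10\,\de_i$. Let $P_i$ be the number of pairs $(p,k)$ such
that $k\in\cK(\la_i,L_i)$ and $p\in B_{\rho_i}$ is a $k$-reversal.

We choose a small $\tau>0$ depending on $\la$, then a small $\e$, and then a
large $R$ satisfying~\eqref{slab}. Let $\tau_i=\tau^{(4/3)^i}$, and let $i_*$ be
the first index with $\tau_{i_*}R^2<1$. Then $i_*=O(\log\log R)$. So for
$i\le i_*$ we have $L_i=O((\log\log R)^2)$ and $\de_i\ge R^{1-o(1)}$. We claim
that for $i\le i_*$:
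\begin{itemize}
\item[$(a_i)$] Every chord with an endpoint in $B_{\rho_i+\de_i}$ and vector in
$\cC(\la_i-\Delta_{i-1})$ has length at most $\de_i$.
\item[$(b_i)$] $P_i\le\tau_iR^2$.
\end{itemize}
For small $\e$, $(a_0)$ follows from~\eqref{slab}. So does $(b_0)$, by
lemma~\ref{sorting} with $\sigma=\la R/20$, because $\vol I\le C\e R^3$.

Assume $(a_i)$ and $(b_i)$. A chord $[x,y]$ as in $(a_{i+1})$ has its vector in
$\cC(\la_i+\Delta_i)$. By $(a_i)$ its length $d$ is at most $\de_i$, so
$B_{2d}(x)\subset B_{\rho_i}$. By lemma~\ref{chords},
\begin{equation}\label{length}
d\le2L_i+C\Delta_i^{-1}P_i^{1/2}.
\end{equation}
For small $\tau$ and large $R$ this is at most $\de_{i+1}$, which proves
$(a_{i+1})$.

Now let $k\in\cK(\la_{i+1},L_{i+1})$. We apply lemma~\ref{sorting} to the set
$\cP$ of $k$-reversals in $B_{\rho_{i+1}}$, with $\sigma=\Delta_i\de_{i+1}/8$.
Consider a chord of $I$. It lies within $2\sigma$ of a line $p+\R k$,
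$p\in\cP$, and the segment $[p,p+k]$ contains a point $x_0\in\Sigma$. If an
endpoint $y$ of the chord had $|y-x_0|>\de_{i+1}$, then $y-x_0$ or $x_0-y$ would
be in $\cC(\la_{i+1}-\Delta_i)$, contradicting $(a_{i+1})$. So each chord
$[x,y]$ of $I$ has length $d\le\de_i$, and $B_{2d}(x)\subset B_{\rho_i}$.

These balls cover $I$. By lemma~\ref{chords}, each of them accounts for at least
$c\Delta_i^2d^2$ of the pairs counted by $P_i$. Vitali's covering lemma gives a
disjoint subfamily such that
$$\vol I\le C\sum d^3\le C\Bigl(\sum d^2\Bigr)^{3/2}\le C\Delta_i^{-3}P_i^{3/2}.$$
Adding over $k$, we obtain
$$P_{i+1}\le e^{C_\la(i+1)^4}R^{-1}P_i^{3/2}\le e^{C_\la(i+1)^4}\tau_i^{3/2}R^2.$$
If $\tau$ is small, then $\tau_i^{1/6}\le e^{-C_\la(i+1)^4}$ for all $i$. This
proves $(b_{i+1})$, and the claim.

In particular $P_{i_*}=0$. Put $\ell=2L_{i_*}$. By~\eqref{length},
\begin{equation}\label{short}
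\text{a chord with an endpoint in $B_R$ and vector in $\cC(2\la)$ has length}
\le\ell .
\end{equation}

We now remove the short chords. By proposition~\ref{basic} there is
$\kappa=\kappa(g)$ such that, within distance $\kappa$ of any point of $\Sigma$,
there are $p,p'\in\Z^3$ with $B_2(p)\cap E=\emptyset$ and $B_2(p')\subset E$.
The function $h(v)=\nu\cdot v-3\la|v|$ is $2$-Lipschitz. So a chord $[x,y]$
yields a $k$-reversal $p$ with
\begin{equation}\label{margin}
|p-x|\le\kappa,\qquad|k|\le|y-x|+2\kappa,\qquad h(k)\ge h(y-x)-4\kappa .
\end{equation}
For $0\le j\le3$, let $P'_j$ be the number of pairs $(p,k)$ such that $p$ is a
$k$-reversal and
$$|p|<(5-j)R/10,\qquad|k|\le\ell+2\kappa,\qquad h(k)\ge4j\kappa .$$
Such points $p$ lie within $\ell+2\kappa$ of $\Sigma$, so
$P_0'\le R^{2+o(1)}$.

For each $k$ occurring in $P'_{j+1}$, apply lemma~\ref{sorting} to the
corresponding reversals with $\sigma=\la R/200$. For small $\e$ the chords of
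$I$ lie within $R/20$ of $\cP$. Their vectors are $tk$ with $t\ge1$, so $h$ is
at least $4(j+1)\kappa$ on them. By~\eqref{short} and~\eqref{margin},
$\vol I\le C\ell^3P_j'$. Since $e^{C\ell^2}=R^{o(1)}$, we get
$P'_{j+1}\le R^{-1+o(1)}P'_j$. Hence $P_3'=0$ for large $R$.

By~\eqref{short} and~\eqref{margin} again, $h(y-x)<16\kappa$ for all
$x,y\in\Sigma\cap B_{R/10}$. Let $R\to\infty$ and then $\la\to0$. We find that
the oscillation of $\nu\cdot x$ on $\Sigma$ is at most $16\kappa$. Together
with~\eqref{slab}, this proves the theorem with $M=8\kappa+1$. \qed

\bigskip

\noindent{\bf Proof of lemma~\ref{chords}:}

By proposition~\ref{basic}, if $A$ is large there are $x',y'\in\Z^3$, within
$\Delta d/20$ of $x$ and $y$ respectively, such that
$$B_{b+2}(x')\cap E=\emptyset,\qquad B_{b+2}(y')\subset E,\qquad b=c\Delta d.$$
The vector $v=y'-x'$ satisfies $|v|\ge L$ and
$\nu\cdot v-\la|v|\ge\Delta d/2$. Let $n=\max\{1,\lfloor2|v|/(3L)\rfloor\}$.
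Choose lattice points $x_0=x',x_1,\dots,x_n=y'$ with $|x_i-x'-iv/n|\le1$. For
large $A$, all the differences $x_i-x_{i-1}$ belong to $\cK(\la,L)$.

Consider the chains $(x_i+w)_{0\le i\le n}$, with $w\in\Z^3\cap B_b$. By the
area bounds, for each $i$ at most $Cb^2$ of the points $x_i+w$ are within
distance $2$ of $\Sigma$. Since $n\le Cb/A$, for large $A$ at least half of the
chains contain no such point. Each of these chains starts outside $E$ and ends
inside $E$, so one of its steps gives a pair $(p,k)$ as required. A given pair
comes from at most $n$ chains. So there are at least $cb^3/n\ge c\Delta^2d^2$
pairs. \qed

\bigskip

For lemma~\ref{sorting} we need a quantitative form of the classical exchange
and round-off argument~\cite{FHS}. It plays the role of Mather's crossing
lemma~\cite{Ma}.

\begin{lemma}\label{crossing}
Let $p$ be a $k$-reversal, and let $E'$ be a lattice translate of $E$ with
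$p\in E'$ and $p+k\notin E'$. Let $B=B_{C|k|}(p)$. Then there is a bounded
$w\in BV$, with compact support in $B$, such that
$$|D(\chi_E+\chi_{E'}+w)|_g(B)\le|D\chi_E|_g(B)+|D\chi_{E'}|_g(B)-e^{-C|k|^2}.$$
\end{lemma}

\begin{proof}
Let $\Sigma'=\partial E'$. There are two ways to gain area.

{\it Cancellation.} Suppose that $\Sigma$ meets $B_{r/4}(y)$ and that
$\chi_E+\chi_{E'}=1$ on all but a small fraction of $B_r(y)$. Replacing this sum
by $1$ on a suitable ball $B_s(y)$, $r/2<s<r$, gains $cr^2$.

{\it Rounding.} Suppose that $\Sigma$ and $\Sigma'$ meet at $y$ with an angle
$\theta\in(0,\pi/2]$ between their tangent planes. Replacing $E$ and $E'$ by
their tangent half-spaces in $B_r(y)$, and freezing the metric, costs $Cr^3$.
The intersection of the half-spaces is a wedge of opening at most $\pi-\theta$,
and rounding its edge gains $c\,\theta^2r^2$. If $r$ is a small multiple of
$\theta^2$, the net gain is $c\,\theta^6$.

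Both surfaces meet $[p,p+k]$. Let $r=C|k|$ with $C$ large. Since the blow-downs
are half-spaces, each of $E$, $E'$ agrees in $B_r(p)$ with a half-space through
$p$, outside a thin slab. By item~3 of proposition~\ref{basic}, exactly two
components of $B_r(p)\setminus\Sigma$ meet $B_{r/2}(p)$. Call them $U\subset E$
and $V$. Each component of $\Sigma\cap B_r(p)$ separates the ball, so only one
of them borders both $U$ and $V$. Call it $S$; it contains
$\Sigma\cap B_{r/2}(p)$. Define $U'$, $V'$, $S'$ in the same way. By hypothesis,
$U'$ meets $V$ and $V'$ meets $U$.

If $S\cap\Sigma'=\emptyset$, then $S$ misses $U'$ or $V'$. So
$U\cap U'=\emptyset$ or $V\cap V'=\emptyset$. The two half-spaces are then
almost opposite, and cancellation applies. The same holds if
$S'\cap\Sigma=\emptyset$. So assume that $S$ meets $\Sigma'$ and $S'$ meets
$\Sigma$.

Let $y$ be a point of $\Sigma\cup\Sigma'$ nearest to $p$. If $|y-p|\le1$, then
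$y\in S'$ is at distance at least $1$ from $\Sigma$. Otherwise $E'\setminus E$
contains a unit ball with $y$ on its boundary. If in this case both surfaces
pass within a small fixed distance $\de$ of $y$, then by the curvature bound $E$
and $E'$ are almost complementary in $B_{\sqrt\de}(y)$, and cancellation
applies. Hence, exchanging the surfaces if necessary, we may assume that
$y\in S$ is at distance at least $\de$ from $\Sigma'$.

By the area and curvature bounds, $y$ is joined to $\Sigma'$ by a path in
$\Sigma\cap B_{r+1}(p)$ of length at most $Cr^2$. Fix a small $r_1<\de$. Let
$y_1$ be the first point of the path whose intrinsic distance to
$\Sigma\cap\Sigma'$ is $r_1$. Where the surfaces are close and almost parallel,
$\Sigma'$ is a normal graph over $\Sigma$. Its height solves a linear uniformly
elliptic equation with bounded coefficients. Harnack's inequality along the path
shows that $y_1$ is at distance at least $e^{-Cr^2}$ from $\Sigma'$. Apply
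Hopf's lemma on the intrinsic disc of radius $r_1$ around $y_1$. It shows that
the surfaces meet, on the boundary of this disc, at an angle
$\theta\ge e^{-Cr^2}$. Rounding completes the proof.
\end{proof}

\noindent{\bf Proof of lemma~\ref{sorting}:}

For $\sigma\le s\le2\sigma$, let $\Omega$ be the $s$-neighbourhood of
$\cP+\R k$. By the bounds on $\sigma$ and $\e$, the set
$\Omega\cap\{|\nu\cdot x|\le2\e R\}$ lies in $B_{3R}$. Let $\chi$ be equal to
$\chi_E$ on $B_{4R}$, and to the indicator function of $\{\nu\cdot x<0\}$
elsewhere. In $\Omega$, the jump set of $\chi$ is
$\Sigma_0=\Sigma\cap\Omega\cap B_{3R}$. Define on $\Omega$
$$f(x)=\sum_{j\ge0}\chi(x+jk)-\sum_{j<0}\bigl(1-\chi(x+jk)\bigr).$$
The sums are finite and $f(x+k)=f(x)-1$. The measure $Df$ descends to
$\Omega/\Z k$, where it is the push-forward of $D\chi$.

For $p\in\cP$ let $q=p+mk$, where $m\ge1$ is the least integer with
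$\chi(q+k)=0$. The map $p\mapsto q$ is injective. Lemma~\ref{crossing} applies
to $p$ and $E'=E-mk$, and gives a function $w_p$ supported in $B_\varrho(p)$,
with $\varrho=C|k|<\sigma$. All the balls $B_\varrho(p)$, $B_\varrho(q)$ lie in
$\Omega\cap B_{4R}$, and they overlap at most $n=C\varrho^3$ times. Put
$$\tilde f=f+\frac1n\sum_{p\in\cP}\sum_{j\in\Z}w_p(\,\cdot+jk),\qquad
\theta=\frac1n\sum_{p\in\cP}\bigl(\chi_{B_\varrho(p)}+\chi_{B_\varrho(q)}\bigr)\le1 .$$
On $\Omega/\Z k$, the measure $D\tilde f$ is the push-forward of
$$(1-\theta)\,D\chi+\frac1n\sum_{p\in\cP}
D(\chi_E+\chi_{E'}+w_p)\big|_{B_\varrho(p)} .$$
Let $u$ be $\tilde f$ truncated to $[0,1]$. Since
$\tilde f(x+k)=\tilde f(x)-1$, the coarea formula and lemma~\ref{crossing} give
\begin{equation}\label{gain}
|Du|_g(\Omega)=|D\tilde f|_g(\Omega/\Z k)\le
|D\chi_E|_g(\Sigma_0)-\frac{\#\cP}n\,e^{-C|k|^2}.
\end{equation}

Near $\partial\Omega$ we have $\tilde f=f$. Suppose that $u(x)\ne\chi(x)$ at
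such a point. Then, for some $j\ge1$, either $\chi(x)=1$ and $\chi(x-jk)=0$, or
$\chi(x)=0$ and $\chi(x+jk)=1$. Along the line $x+\R k$ the function $\chi$
starts with the value $1$ and ends with the value $0$. So in both cases
$x\in I$. By the coarea formula we can choose $s$ so that
$$\int_{\partial\Omega}|u-\chi|\,d\cH^2\le\frac{\vol I}\sigma .$$
The function $v=(u-\chi)\chi_\Omega$ has compact support. By item~4 of
proposition~\ref{basic},
$$|D\chi_E|_g(\Sigma_0)\le|Du|_g(\Omega)+C\,\frac{\vol I}\sigma .$$
Together with~\eqref{gain}, this proves the lemma. \qed

\end{document}
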